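\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbf F}
\newcommand{\ga}{\mathfrak a}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hh}{\mathrm h}
\newcommand{\stm}[1]{\medskip\noindent{\bf #1}}
\newcommand{\sub}[1]{\bigskip\noindent{\bf #1}\medskip}
\numberwithin{equation}{section}
\begin{document}
\title{Arithmetic Gevrey series with algebraic exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The purpose of this article is to extend the theorems of Siegel--Shidlovskii and Beukers beyond $E$-functions, to entire series whose differential equations may have irrational algebraic exponents. The class we treat contains all $E$-functions and is stable under products and under fractional integration of any algebraic order.

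We begin with some notation. Fix an embedding $\Qb\subset\bC$, and put $\theta=z\,d/dz$ and $(a)_n=a(a+1)\cdots(a+n-1)$. A \emph{$G$-function} is a holonomic series $\sum c_nz^n\in\Qb[[z]]$ such that the conjugates of $c_n$ and the common denominator of $c_0,\dots,c_n$ grow at most geometrically. Consider the operators
$$\mathcal B\Big(\sum c_nz^n\Big)=\sum \frac{c_n}{n!}z^n,\qquad
H_{a,b}\Big(\sum c_nz^n\Big)=\sum \frac{(a)_n}{(b)_n}c_nz^n .$$
The \emph{$E$-functions} are the images of the $G$-functions under $\mathcal B$. When $\Re b>\Re a>0$, the \emph{twist} $H_{a,b}$ is a normalized fractional integral:
$$H_{a,b}f(z)=\frac{\Gamma(b)}{\Gamma(a)\Gamma(b-a)}\int_0^1t^{a-1}(1-t)^{b-a-1}f(tz)\,dt .$$

Let $\mathbf G^*$ be the smallest $\Qb$-algebra of power series which contains the $G$-functions and is stable under the substitutions $z\mapsto cz^r$ ($c\in\Qb$, $r\ge1$) and under all twists with $a\in\Qb$, $b\in\Qb\setminus\bZ_{\le0}$. Let $\mathbf E^*$ be the smallest $\Qb$-algebra which contains $\mathcal B(\mathbf G^*)$ and is stable under the same twists. Its elements are entire functions of exponential type. Besides the $E$-functions, it contains, for arbitrary algebraic parameters:
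\begin{itemize}
\item the series $\sum c_nz^n/(b)_n$, where $\sum c_nz^n$ is any $G$-function;
\item the Mellin integrals $\int_0^1t^{a-1}f(tz)\,dt$ of its own elements, hence also iterated integrals of this kind;
\item Humbert's series in any number of variables along a line, namely $H_{1,b}\,\mathcal B\prod_i(1-c_iz)^{-a_i}$;
\item the hypergeometric series ${}_pF_q(cz^{q-p+1})$ with $p\le q$.
\end{itemize}

The algebraic relations between values of $E$-functions are well understood. Siegel \cite{Si} and Shidlovskii \cite{Sh} determined the transcendence degree, and Andr\'e \cite{A1,A2} recovered their theorem from the structure of $E$-operators. Beukers \cite{Be} then showed that every relation comes from a functional one. A recent direct treatment of these results is \cite{AF}. Manjra and Remmal \cite{MR} characterized $E$-operators by two conditions: the slopes of the Newton--Ramis polygon lie in $\{-1,0\}$, and a product of normalized $p$-adic radii of convergence is non-zero. The second condition forces the exponents at $0$ to be rational \cite[2.3.3]{MR}.

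Irrational exponents therefore lie outside this theory. The denominators then grow in general like a power of $n!$ (see Galochkin \cite{Ga}), which is too fast for Siegel's construction. The published results known to us are linear independence statements for particular hypergeometric series, mostly over $\bQ$ or an imaginary quadratic field; see \cite{Os} and the survey \cite{FN}. Recall that hypergeometric series do not even generate the $E$-functions \cite{FJ}. We prove the following.

\stm{Theorem 1.1.} \emph{Let $f={}^t(f_1,\dots,f_m)$ be a vector of elements of $\mathbf E^*$ satisfying a system $f'=Mf$ with $M\in \mathrm M_m(\Qb(z))$. Let $\xi\in\Qb^{\times}$ be a point which is not a pole of $M$. Then:}
\begin{itemize}
\item[(1)] \emph{for every homogeneous $P\in\Qb[X_1,\dots,X_m]$ with $P(f(\xi))=0$, there is $Q\in\Qb[z,X]$, homogeneous in $X$, such that $Q(z,f(z))=0$ and $Q(\xi,X)=P(X)$;}
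\item[(2)] $\operatorname{tr.deg}_{\Qb}\Qb(f(\xi))=\operatorname{tr.deg}_{\Qb(z)}\Qb(z,f(z))$.
\end{itemize}

\stm{Corollary 1.2.} \emph{An element of $\mathbf E^*$ which is not a polynomial takes transcendental values at all but finitely many algebraic points.}

\stm{Corollary 1.3.} \emph{Let $f_1,\dots,f_r$ be $E$-functions. Let $\alpha_1,\dots,\alpha_r$ be irrational algebraic numbers with positive real parts, pairwise incongruent modulo $\bZ$. Assume that no $f_i$ has the form $(\theta+\alpha_i)g$ with $g$ an $E$-function. Then the numbers
$$\int_0^1t^{\alpha_i-1}f_i(t)\,dt\qquad(1\le i\le r)$$
are algebraically independent over the field generated by all values of all $E$-functions at algebraic points. For a given $f_i$ which is not a polynomial, the assumption excludes only finitely many irrational $\alpha_i$.}

\medskip
The assumption is necessary, since the integral equals $g(1)$ when it fails. We actually prove Theorem 1.1 for all non-resonant specializations of \emph{$E$-families} (Theorem 6.3). These are series which depend on parameters $\nu$ and satisfy contiguity relations under $\nu\mapsto\nu+k$. The proof depends on these relations, so it does not cover every operator satisfying the first condition of \cite{MR}.

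The idea is to keep the parameters as variables during the auxiliary construction. On the basis $\frac{z^a}{a!}\binom{\nu}{b}$, the coefficients of a family have geometric growth. A relation which does not lift then yields a non-zero polynomial $\Delta(z,\nu)$ with small coefficients on this basis, which vanishes to high order at $z=\xi$ for many integer translates of the parameter. This is impossible, because $\xi^T/T!$ and $\binom{\alpha}{T}$, for $\alpha$ irrational, have heights growing faster than $T$. The primes responsible for the height of $\binom\alpha T$ are those which rule out irrational exponents in \cite[2.3.2]{MR}. Here they take the place of Shidlovskii's lemma.

Several ingredients are borrowed. The auxiliary forms are a variant of Chudnovsky's graded Pad\'e approximants \cite{Ch}, developed in \cite{Zu,FR}. The use of binomial polynomials goes back to Fel'dman (see \cite{FN}), and the systematic use of contiguity to Dwork \cite{Dw}. The geometric part of the zero estimate follows Masser--W\"ustholz \cite{MW} and Philippon \cite{Ph}, and the appeal to heights is in the spirit of Faltings' product theorem \cite{Fa}.

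Section 2 contains estimates on sizes and heights. Section 3 introduces $E$-families and shows that they account for all of $\mathbf E^*$. The zero estimate is proved in Section 4, and the auxiliary forms are built in Section 5. Section 6 completes the proofs.

\section{Notation and elementary results}

Throughout, $\bN=\bZ_{\ge0}$, and $K\subset\bC$ is a number field which we enlarge when needed. We write $\nu=(\nu_1,\dots,\nu_s)$ for $s\ge0$ indeterminates, $\kk=K(\nu)$, and $\mathbf 1_i$ for the unit vectors of $\bZ^s$. A point $\omega\in K^s$ is \emph{non-resonant} if $1,\omega_1,\dots,\omega_s$ are linearly independent over $\bQ$. The \emph{house} of an algebraic number is the largest modulus of its conjugates, and $\hh$ denotes the absolute logarithmic Weil height.

\sub{2.1 Size of polynomials}

The \emph{standard basis} of $K[z,\nu]$ consists of the polynomials
$$\frac{z^a}{a!}\binom{\nu_1}{b_1}\cdots\binom{\nu_s}{b_s}.$$
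A finite set of polynomials has \emph{size at most $t$} if its members have degree at most $t$ and if, after multiplication by one positive integer $\le e^t$, all their coordinates on this basis are algebraic integers of house $\le e^t$.

\stm{Lemma 2.1.1.} \emph{Let $t\ge1$. The following operations take sets of size $O(t)$ to sets of size $O(t)$:}
\begin{itemize}
\item \emph{products of two elements, and sums of $e^{O(t)}$ elements with integer coefficients of modulus $e^{O(t)}$;}
\item \emph{the derivations $\partial_z^a$ (all $a\ge0$ at once) and $\partial/\partial\nu_i$;}
\item \emph{the substitutions $z\mapsto cz$ and $\nu\mapsto E\nu+k$, where $c\in K$ and $E\in\mathrm M_s(\bZ)$ are fixed, $k\in\bZ^s$ and $|k|=O(t)$.}
\end{itemize}
\emph{If $a(\nu)$ is a fixed affine form with rational coefficients, the polynomials $(a+i)_m/m!$, for $0\le i,m\le t$, form a set of size $O(t)$.}

\begin{proof}
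The coordinates of $Q$ are the iterated differences at $\nu=0$ of the polynomials $\partial_z^aQ(0,\nu)$. In degree $O(t)$, having size $O(t)$ thus means that the numbers $\partial_z^aQ(0,k)$, $k\in\bZ^s$, have a common denominator $e^{O(t)}$, and have house $e^{O(t)}$ for $|k|=O(t)$. With Leibniz' formula, this settles all the operations except $\partial/\partial\nu_i$. That derivation equals $\sum_{j\ge1}(-1)^{j-1}\nabla_i^j/j$, where $\nabla_i$ is the forward difference, and $\operatorname{lcm}(1,\dots,n)=e^{O(n)}$. The last assertion holds because $D^{2m}(x)_m/m!$ is an integer when $x\in D^{-1}\bZ$.
\end{proof}

\sub{2.2 Heights of binomial coefficients}

\stm{Lemma 2.2.1.} \emph{If $\alpha$ is algebraic and irrational, then $\frac1T\hh\big(\binom{\alpha+k}{T}\big)\to\infty$ as $T\to\infty$, uniformly in $k\in\bZ$.}

\begin{proof}
By Chebotarev's theorem there is a set $S$ of primes, of positive density, modulo which the minimal polynomial of $\alpha$ keeps its degree and does not split into linear factors. Each $p\in S$ lies below a place $v$ of $\bQ(\alpha)$ with $|\alpha+j|_v=1$ for all $j\in\bZ$. At this place $|\binom{\alpha+k}{T}|_v=|T!|_v^{-1}$. The height is therefore at least $(\deg\alpha)^{-1}\sum_{p\in S}\lfloor T/p\rfloor\log p$, and $\sum_{p\in S}1/p$ diverges.
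\end{proof}

\sub{2.3 Two B\'ezout inequalities}

Let $I$ be a complex polynomial ideal generated in degree $\le D$. We use B\'ezout's inequality in the form
\begin{equation}\label{bez}
\sum_Z \ell_Z(I)\deg Z\le D^e ,
\end{equation}
where $Z$ runs over the irreducible components of codimension $e$ of the zero set $V(I)$, and $\ell_Z(I)$ is the length of $I$ along $Z$. It follows from \cite[12.3]{Fu} applied to $e$ general combinations of the generators. We also need an arithmetic version adapted to the standard basis.

\stm{Lemma 2.3.1.} \emph{Let $y=(y_1,\dots,y_e)$ be $e\ge1$ of the variables $z,\nu_1,\dots,\nu_s$, and let $G_1,\dots,G_e,\Phi\in K[y]$ have size $O(t)$. Then
$$\sum_p m_p\,\hh(\Phi(p))=O(t^{e+1}),$$
where $p$ runs over the isolated common zeros of $G_1,\dots,G_e$ and $m_p$ is the multiplicity.}

\begin{proof}
We perturb the system as in \cite{Ca}. Take an integer $D=O(t)$ exceeding all the degrees, and put $G_i^u=G_i+uM_i$, where $M_i$ is the standard basis element of degree $D$ in $y_i$ alone. Let $\mathcal P_n$ be the space of polynomials in $y$ of degree $\le n$. For $u\in\bC^\times$, the leading form of $G_i^u$ is a multiple of $y_i^D$. Hence $\mathcal P_{eD}$ maps onto $\mathcal A_u=\bC[y]/(G^u)$, and $(G^u)\cap\mathcal P_{(e+1)D}=\sum G_i^u\mathcal P_{eD}$. Let $X$ be an indeterminate and consider the map
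$$\mathcal P_{eD}[X]^{e+1}\longrightarrow\mathcal P_{(e+1)D}[X],\qquad (Q_i)\longmapsto (X-\Phi)Q_0+\sum G_i^uQ_i .$$
Its cokernel is $\mathcal A_u[X]/(X-\Phi)$. Its maximal minors therefore generate the ideal of $\bC[X]$ generated by the characteristic polynomial of $\Phi$ on $\mathcal A_u$.

Choose a non-zero maximal minor $W(u,X)$ in the standard bases. The matrix has $O(t^e)$ rows, and its entries are affine in $u,X$. By Lemma 2.1.1, a non-zero integer multiple of $W$ has integral coefficients of house $e^{O(t^{e+1})}$. Let $W_0(X)\ne0$ be the coefficient of the lowest power of $u$ in $W$. As $u\to0$, exactly $m_p$ zeros of $G^u$, counted with multiplicity, tend to $p$. So $\prod_p(X-\Phi(p))^{m_p}$ divides $W_0$. By Landau's inequality, the heights of the roots of $W_0$ have sum $O(t^{e+1})$.
\end{proof}

\section{$G$-families and $E$-families}

\sub{3.1 Definitions}

Let $\Pi\subset K[\nu]$ be the multiplicative set generated by $K^\times$ and the non-zero affine forms with rational coefficients. Let $\sigma\in\{0,1\}$. A series $F=\sum a_n(\nu)z^n/n!^{\sigma}\in\kk[[z]]$ is a \emph{$G$-family} ($\sigma=0$) or an \emph{$E$-family} ($\sigma=1$) if it satisfies the following conditions.
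\begin{itemize}
\item[(F1)] There are $c>0$ and elements $d_n\in\Pi$ such that, for every $n$, $\{d_n,d_na_0,\dots,d_na_n\}$ is a set of polynomials of size $\le c(n+1)$.
\item[(F2)] The $\theta^jF$ generate a module of finite type over $\kk[z,1/D]$, for some $D\in K[z]$ with $D(0)=1$. For an $E$-family we require $D=1$.
\item[(F3)] The series $\theta^jF(z,\nu+k)$, with $j\in\bN$ and $k\in\bZ^s$, span a space of finite dimension over $\kk(z)$.
\end{itemize}
No element of $\Pi$ vanishes at a non-resonant point $\omega$, so $F(z,\omega)\in K[[z]]$ is well defined.

By the theorems of Chudnovsky and Katz, the minimal operator of a $G$-function is Fuchsian with rational exponents (see \cite{DGS} or \cite[\S1]{MR}). A $G$-function is therefore a $G$-family independent of $\nu$.

\sub{3.2 Stability properties}

We shall use the following standard fact several times. Over a localization of $k[z]$, with $k$ a field of characteristic $0$, a module of finite type with a connection $d/dz$ has no torsion.

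\stm{Lemma 3.2.1.} \emph{The $G$-families and the $E$-families form two $K[z,\nu]$-algebras. Both are stable under $\theta$, $\partial/\partial\nu_i$, and $\nu\mapsto E\nu+k$, where $E\in\mathrm M_s(\bZ)$, $\det E\ne0$ and $k\in\bZ^s$. The first is also stable under $z\mapsto cz^r$.}

\begin{proof}
Condition (F1) follows from Lemma 2.1.1. One takes the denominators $d_nd_n'$ for a sum or a product, and $d_n^2$ for a derivative in $\nu$. For (F2) and (F3), start from finite sets of generators. Take their union for a sum, their products for a product, their union with their derivatives for $\partial/\partial\nu_i$, and their images for a substitution. The base rings are Noetherian, so submodules remain of finite type.
\end{proof}

\stm{Proposition 3.2.2.} \emph{Let $a,b\in\bQ+\sum\bZ\nu_i$, with $b\notin\bZ_{\le0}$. Then $H_{a,b}$ preserves $G$-families and $E$-families, and $\mathcal B$ takes $G$-families to $E$-families.}

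\begin{proof}
Write $F=\sum c_nz^n$ and $\widetilde F=\sum\gamma_nc_nz^n$, where $\gamma_n=(a)_n/(b)_n$ or $\gamma_n=1/n!$.

\emph{Condition} (F1). There is nothing to prove for $\mathcal B$. For the twist, multiply $d_n$ by $(b)_n/n!$. For $m\le n$ we have
$$\frac{(b)_n}{n!}\gamma_m=\frac{(a)_m}{m!}\,\frac{(b+m)_{n-m}}{(n-m)!}\binom nm^{-1},$$
and $\binom nm$ divides $\operatorname{lcm}(1,\dots,n)$. So Lemma 2.1.1 applies.

\emph{Condition} (F2). This condition amounts to a recurrence
$$\sum_{j=0}^JP_j(n)c_{n-j}=0,\qquad P_j\in\kk[n],\quad \deg P_j\le m,$$
such that $\sum p_jz^j$ is a power of $D$, where $p_j$ is the coefficient of $n^m$ in $P_j$. In the two cases put, respectively,
$$R_j(n)=\prod_{i=1}^j(n+a-i)\prod_{i=j+1}^J(n+b-i),\qquad R_j(n)=\prod_{i=j}^{J-1}(n-i).$$
For $n\ge J$, the product $R_j(n)\gamma_{n-j}$ does not depend on $j$. So the coefficients of $\widetilde F$ satisfy the recurrence given by the polynomials $P_jR_j\prod_{i=0}^{J-1}(n-i)$. For the twist, the $R_j$ are monic of equal degree and $D$ is unchanged. For $\mathcal B$, only the term $j=0$ has maximal degree and $D$ is replaced by $1$.

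\emph{Condition} (F3). We count dimensions, as in \cite{Li}. We may assume $a\notin\bZ_{\le0}$, since otherwise $\widetilde F$ is a polynomial. Let $M$ be the module generated over $\kk[z,1/(zD)]$ by all the $\theta^jF(z,\nu+k)$. It is an increasing union of modules of finite type with connection, of bounded rank. The successive quotients have no torsion, so the union is stationary. Let $u_1,\dots,u_r$ generate $M$. For a suitable power $D_1$ of $zD$ and $c$ large, the $\kk$-spaces
$$M_J=D_1^{-J}\sum_i\kk[z]_{\le cJ}\,u_i\qquad(J\ge1)$$
increase, exhaust $M$, and satisfy $zM_J+\theta M_J\subset M_{J+1}$ and $\dim M_J\le c'J$.

Take series $G_1,\dots,G_t$ among the $\theta^j\widetilde F(z,\nu+k)$ such that $1,G_1,\dots,G_t$ are linearly independent over $\kk(z)$. For $n$ large, the $n$-th coefficient of each of them has the form $\gamma_nr(n)u_n$, with $\sum u_nz^n\in M$ and $r\in\kk(n)$. For the twist, the denominator of $r$ divides $\prod_{|i|\le i_0}(n+a+i)(n+b+i)$ for some $i_0$, and
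$$\gamma_{n-l}/\gamma_n=\prod_{i=1}^l\frac{n+b-i}{n+a-i}.$$
Put $\delta_J(n)=\prod_{|i|\le J+i_0}(n+a+i)^2(n+b+i)$. For $\mathcal B$, both $r$ and $\gamma_{n-l}/\gamma_n$ are polynomials, and we put $\delta_J=1$.

Let $J$ be large and $0\le l\le J$. In both cases $\delta_J(n)r(n-l)\gamma_{n-l}/\gamma_n$ is a polynomial of degree $\le7J$. So the coefficients of $z^lG_i$ are eventually $\gamma_nw_n/\delta_J(n)$, with $\sum w_nz^n\in M_{9J}$. These $t(J+1)$ series are linearly independent modulo polynomials. Hence $t\le9c'$, which proves (F3).
\end{proof}

\stm{Corollary 3.2.3.} \emph{Any finitely many elements of $\mathbf E^*$ have the form $F_i(z,\omega)$, where the $F_i$ are $E$-families and $\omega$ is non-resonant.}

\begin{proof}
Their construction involves finitely many twists. Choose a basis $1,\omega_1,\dots,\omega_s$ of $K$ over $\bQ$ such that the parameters of these twists lie in $\bQ+\sum\bZ\omega_i$. Repeat the construction with $\nu$ in place of $\omega$.
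\end{proof}

\sub{3.3 Contiguous systems}

Let $\omega$ be non-resonant, and let $q\in K[\nu]$ satisfy $q(\omega+k)\neq0$ for all $k\in\bN^s$. Put
$$\mathcal R=K[z,1/z,\nu]\big[1/q(\nu+k):k\in\bN^s\big].$$
A \emph{contiguous system at $\omega$} consists of a column $\FF$ of $v$ $E$-families, a matrix $A\in\mathrm M_v(K[z,\nu,1/q])$, and matrices $B_k\in\mathrm{GL}_v(\mathcal R)$ for $k\in\bN^s$, such that
\begin{gather}
\theta\FF=A\FF,\qquad \FF(z,\nu+k)=B_k\FF(z,\nu),\label{sys}\\
B_{k+l}(\nu)=B_l(\nu+k)B_k(\nu),\qquad \theta B_k+B_kA=A(\nu+k)B_k.\label{comp}
\end{gather}
The system $\theta Y=A(z,\omega)Y$ has a singularity of the first kind at $0$ and no other finite singularity. So the formal solution $\FF(z,\omega)$ converges and is entire. With $\rho=\max(1,\deg_zA)$, Gronwall's lemma gives
\begin{equation}\label{growth}
\|\FF(z,\omega)\|\le\exp O(1+|z|^\rho).
\end{equation}

\stm{Lemma 3.3.1.} \emph{Consider finitely many $E$-families $F$ and a non-resonant point $\omega$. There is a contiguous system $\FF'$, at a non-resonant point $\omega'$, such that each $F(z,\omega)$ is a $K(z)$-linear combination of the components of $\FF'(z,\omega')$.}

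\begin{proof}
Let $V$ be the $\kk(z)$-space spanned by all the $\theta^jF(z,\nu+k)$. Those with $k$ in a large finite set span $V$. By (F2) they generate a free $\kk[z]$-module of finite rank, stable under $\theta$. Take a basis $\FF$ of this module. After multiplication by a polynomial in $\nu$, it consists of $E$-families. It satisfies \eqref{sys} and \eqref{comp} for all $k,l\in\bZ^s$, with $A\in\mathrm M_v(\kk[z])$ and $B_k\in\mathrm{GL}_v(\kk(z))$. Comparing orders of poles in \eqref{comp} shows that $B_k$ has no finite pole other than $z=0$. Since $B_k^{-1}=B_{-k}(\nu+k)$, we get $B_k\in\mathrm{GL}_v(\kk[z,1/z])$.

Let $q_0(\nu)$ be a common denominator of $A$ and the $B_{\pm\mathbf 1_i}$. Choose a non-singular integer matrix $E$ such that the leading form of $q_0$ does not vanish on $E\,\mathbb R_{\ge0}^s\setminus\{0\}$. The matrices $A$ and $B_{E\mathbf 1_i}^{\pm1}$ have a common denominator $q_1$ which is a product of translates of $q_0$. Its leading form is a power of that of $q_0$. So there is $k_0\in\bZ^s$ with $q_1(\omega+k_0+Ek)\ne0$ for all $k\in\bN^s$.

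For each $F$, write $p\,F(z,\nu-k_0)=\sum_jp_jF_j$, where the $F_j$ are the components of $\FF$, $p,p_j\in K[z,\nu]$ and $p\ne0$. Let $\alpha$ be a multi-index of least length with $\partial_\nu^\alpha p(z,\omega+k_0)\ne0$. Applying $\partial_\nu^\alpha$ shows that $F(z,\omega)$ is a $K(z)$-combination of the $\partial_\nu^\beta F_j(z,\omega+k_0)$ with $|\beta|\le|\alpha|$.

Adjoin to $\FF$ all its derivatives in $\nu$ up to the largest of these orders. Differentiating \eqref{sys} and \eqref{comp} gives identities of the same shape for the enlarged vector. The new matrices are block triangular, and their denominators are powers of the old ones. It remains to substitute $E\nu$ for $\nu$ and to put $\omega'=E^{-1}(\omega+k_0)$.
\end{proof}

\section{A zero estimate}

The number of vanishing conditions in the next theorem may be an arbitrarily small fraction of the number of coefficients. The result is therefore arithmetic in nature.

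\stm{Theorem 4.1.} \emph{Let $\xi\in K^\times$, let $\omega\in K^s$ be non-resonant, and let $C,\eta>0$. For $T$ large, there is no non-zero $\Delta\in K[z,\nu]$ of size $\le CT$ such that}
$$\ord_{z=\xi}\Delta(z,\omega+k)\ge\eta T\qquad\text{\emph{for all} }k\in\bZ^s\cap[0,\eta T]^s .$$

\begin{proof}
Suppose that such a $\Delta$ exists for arbitrarily large integers $T$. Put $h=\lfloor\eta T/(s+2)\rfloor$ and $\Gamma_j=\bZ^s\cap[0,jh]^s$. Let $\bZ^s$ act on $\bC^{1+s}$ by translation of $\nu$.

\emph{Step 1: a component with many translates.} For $0\le j\le s+1$, let $I_j$ be the ideal generated by the $\partial_z^a\Delta(z,\nu+k)$ with $a\le jh$ and $k\in\Gamma_j$. These generators form a set of size $O(T)$, and they vanish on $\Sigma_j=(\xi,\omega)+\Gamma_{s+1-j}$. Let $n_j$ be the largest dimension of a component of $V(I_j)$ meeting $\Sigma_j$. Then $s\ge n_0\ge\dots\ge n_{s+1}\ge0$, so $n_j=n_{j+1}$ for some $j$.

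Take a component $Z$ of $V(I_{j+1})$ of this dimension which meets $\Sigma_{j+1}$, and let $e\ge1$ be its codimension. For $k\in\Gamma_1$, the translate $Z+k$ lies in $V(I_j)$ and meets $\Sigma_j$. It is thus a component of $V(I_j)$. Moreover, $\partial_z^aG$ vanishes on it for all $G\in I_j$ and $a\le h$.

Put $\varepsilon=0$ if $Z$ is invariant under translations of $z$, and $\varepsilon=1$ otherwise. We claim that
\begin{equation}\label{len}
\ell_{Z+k}(I_j)\ge(h+1)^\varepsilon .
\end{equation}
Indeed, if $\varepsilon=1$, the prime ideal $\mathfrak p$ of $Z+k$ contains some $g$ with $\partial_zg\notin\mathfrak p$. In the local ring at $\mathfrak p$, consider the ideals
$$\{G:\partial_z^aG\in\mathfrak p\text{ for all }a<i\},\qquad 0\le i\le h+1.$$
They contain $I_j$, and the powers of $g$ show that they decrease strictly.

\emph{Step 2: $Z$ is a linear subvariety.} The stabilizer of $Z$ in $\bC^{1+s}$ is an algebraic subgroup, hence a vector subspace. Let $H$ be its intersection with $\bZ^s$. This is a saturated lattice, say of rank $m$. The stabilizer has dimension at least $m+1-\varepsilon$, so $e\le s-m+\varepsilon$.

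The number $N$ of classes of $\Gamma_1$ modulo $H$ is at least $(h+1)^{s-m}$. By \eqref{bez} and \eqref{len}, $N(h+1)^\varepsilon\le(CT)^e$. For $T$ large this forces
$$e=s-m+\varepsilon\qquad\text{and}\qquad N=O(h^{s-m}).$$
Hence $Z$ is a translate of the space spanned by $H$, together with the $z$-axis if $\varepsilon=0$.

Some class contains $\gg h^m$ points of $\Gamma_1$, so $H$ has $\gg h^m$ points in $[-h,h]^s$. A sublattice of $\bZ^s$ of rank $m\ge1$ with last successive minimum $\lambda$ has $O(h^{m-1}(1+h/\lambda))$ points in this cube. So $\lambda$ is bounded, and $H$ belongs to a finite set independent of $T$. We may assume that $H$ is fixed. After a unimodular change of the variables $\nu$, we may also assume $H=\{0\}^{s-m}\times\bZ^m$. The point $\omega$ remains non-resonant, and sizes remain $O(T)$.

\emph{Step 3: reduction to isolated points.} Let $y$ be the $e$ coordinates that are constant on $Z$. They are $\nu_1,\dots,\nu_{s-m}$, together with $z$ if $\varepsilon=1$. Expand the generators of $I_j$ on the standard basis in the other variables. The coefficients form a set of size $O(T)$ in $K[y]$. Let $J$ be the ideal they generate.

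A point lies in $V(J)$ exactly when the whole fibre above it lies in $V(I_j)$. As the $Z+k$ are components of $V(I_j)$, their images are $N$ isolated points $p$ of $V(J)$. The argument for \eqref{len} shows that $J$ has length at least $(h+1)^\varepsilon$ at each of them.

Choose successively $e$ combinations $G_1,\dots,G_e$ of the generators of $J$. We require that $G_{i+1}$ vanish identically on no component of $V(G_1,\dots,G_i)$ passing through one of the points $p$. There are at most $(CT)^i$ such components, and for $i<e$ none lies in $V(J)$. So integer coefficients bounded by $(CT)^i$ suffice. The $G_i$ then have size $O(T)$. The points $p$ are isolated zeros of this system, with multiplicities satisfying $\sum m_p\ge(h+1)^e$.

\emph{Step 4: heights.} If $\varepsilon=1$, then $z=\xi$ at every $p$, and we take $\Phi=z^T/T!$. If $\varepsilon=0$, then $\nu_1$ is one of the coordinates $y$ and takes a value in $\omega_1+\bZ$ at every $p$. We then take $\Phi=\binom{\nu_1}{T}$. By Stirling's formula in the first case and Lemma 2.2.1 in the second, $\min_p\hh(\Phi(p))/T\to\infty$. Therefore $T^{-e-1}\sum m_p\hh(\Phi(p))\to\infty$, contradicting Lemma 2.3.1.
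\end{proof}

\section{Auxiliary forms}

Fix a contiguous system $\FF$ at $\omega$, a point $\xi\in K^\times$, and a row $\lambda\in K^v$ such that
$$\lambda\varphi=0,\qquad\text{where }\varphi=\FF(\xi,\omega).$$
We say that $\lambda$ \emph{lifts} if $\lambda=x(\xi)$ for some row $x\in K[z]^v$ with $x(z)\FF(z,\omega)=0$. Throughout this section we assume that $\lambda$ does not lift. In particular $\lambda\ne0$.

\sub{5.1 Transport of the relation}

On the disc $|z-\xi|\le|\xi|/2$, define $U_0$ by $\theta U_0=-U_0A(z,\omega)$ and $U_0(\xi)=\mathbb I_v$. Put $U_k=U_0B_k(z,\omega)^{-1}$ for $k\in\bN^s$. By \eqref{sys} and \eqref{comp},
\begin{equation}\label{U}
\theta U_k=-U_kA(z,\omega+k),\qquad U_k(z)\FF(z,\omega+k)=\varphi .
\end{equation}
Let $x=(x_1,\dots,x_v)$ be a row of indeterminates. A \emph{form} is a polynomial homogeneous in $x$. For a form $P\in\mathcal R[x]$ and a row $w\in\bC^v$, put
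$$P^{(k)}(z,w)=P(z,\omega+k,wU_k(z)).$$
The operators
$$\mathcal DP=\theta P-\sum_j(xA)_j\frac{\partial P}{\partial x_j},\qquad \mathcal S_iP=P(z,\nu+\mathbf 1_i,xB_{\mathbf 1_i}^{-1})$$
preserve the degree in $x$ and satisfy
\begin{equation}\label{DS}
(\mathcal DP)^{(k)}=\theta P^{(k)},\qquad(\mathcal S_iP)^{(k)}=P^{(k+\mathbf 1_i)} .
\end{equation}

Let $\ga_n$ be the homogeneous ideal of $\mathcal R[x]$ spanned by the forms $P$ such that $P^{(k)}(z,\lambda)\equiv0$ whenever all $k_i\ge n$. These ideals increase, so they are constant from some $n$ on. For $k=(n,\dots,n)$, replace $\omega$ by $\omega+k$ and $\lambda$ by $\lambda U_k(\xi)$. The new relation does not lift either, since $B_k(z,\omega)\in\mathrm{GL}_v(K[z,1/z])$. We may thus assume
\begin{equation}\label{stab}
\ga_0=\ga_1=\cdots=:\ga .
\end{equation}

The next lemma is where we use the assumption on $\lambda$. Its proof is close to the argument for Andr\'e's theorem on specialization of solution algebras \cite{A3}.

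\stm{Lemma 5.1.1.} \emph{There is an entire map $\tau\mapsto w(\tau)\in\bC^v$ with $w(0)=\lambda$ such that}
\begin{itemize}
\item[(1)] \emph{$P^{(k)}(z,w(\tau))\equiv0$ for all forms $P\in\ga$ and all $k\in\bN^s$;}
\item[(2)] \emph{the function $y(\tau)=w(\tau)\varphi$ is not identically zero.}
\end{itemize}

\begin{proof}
Let $G\subset\mathrm{GL}_v(\bC)$ be the differential Galois group of $\bC(z)(U_0)$ over $\bC(z)$, acting by $U_0\mapsto gU_0$. An identity $P^{(k)}(z,\lambda)=0$ is a polynomial relation over $\bC(z)$ among the entries of $U_0$. It therefore implies $P^{(k)}(z,\lambda g)=0$ for all $g\in G$. So (1) holds for $w(\tau)=\lambda\exp(\tau X)$, for any $X\in\operatorname{Lie}G$. Suppose that (2) fails for every $X$. Then $\lambda G^\circ\varphi=0$.

Let $m\in G$ be the monodromy around $0$. The system has no singularity in $\bC^\times$, so an algebraic function in $\bC(z)(U_0)$ fixed by $m$ is rational. Hence $m$ generates $G/G^\circ$. As $\FF(z,\omega)$ is single-valued, \eqref{U} gives $m\varphi=\varphi$. It follows that $\lambda G\varphi=0$.

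The rows $\lambda gU_0$, $g\in G$, thus annihilate $\FF(z,\omega)$. They span a $G$-stable subspace of $\bC(z)(U_0)^v$, whose reduced echelon basis lies in $\bC(z)^v$. So $\lambda U_0$ is a combination, with meromorphic coefficients, of linear relations over $\bC(z)$ among the components of $\FF(z,\omega)$. These components lie in $K[[z]]$, so such relations are spanned by those in $K[z]^v$. The latter form a saturated submodule, a basis of which stays independent at $z=\xi$. The coordinates of $\lambda U_0$ on this basis are then holomorphic at $\xi$. So $\lambda$ lies in the span of the values at $\xi$ of this basis, over $\bC$ and hence over $K$. This means that $\lambda$ lifts, a contradiction.
\end{proof}

\sub{5.2 Construction}

Consider the graded ring $\kk(z)[x]/\ga\,\kk(z)[x]$. Choose a basis $\mathcal M_N$ of its part of degree $N$ consisting of monomials. This basis is not empty. Otherwise some non-zero $p\in K[z,\nu]$ would satisfy $px_j^N\in\ga$ for all $j$, which would force $p(z,\omega+k)=0$ for all $k\in\bN^s$. For $N$ large, $|\mathcal M_N|$ is therefore a non-zero polynomial in $N$.

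Put $d=[K:\bQ]$ and, with $\rho$ as in \eqref{growth},
$$\delta=\frac1{2d\rho(s+1)} .$$
We shall choose an integer $L\ge3$ below. We then fix $N>L$ such that $|\mathcal M_{N-j}|\ge\frac12|\mathcal M_N|$ for $0\le j\le L$. We also fix a non-zero $\kappa\in K[z,\nu]$ such that the product of $\kappa$ with any monomial of degree $N$ is congruent modulo $\ga$ to a $K[z,\nu]$-combination of $\mathcal M_N$. Implied constants may depend on all these data.

Let $T$ be a large integer and $n=\lfloor\delta T\rfloor$. We look for forms
$$P_j=\kappa\sum_{\mu\in\mathcal M_{N-j}}p_{j\mu}(z,\nu)\,\mu\qquad(0\le j\le L),$$
where each $p_{j\mu}$ has degree $\le n$ in each variable. By the choice of $\kappa$,
\begin{equation}\label{cong}
\sum_{j=0}^LP_j\cdot(x\FF)^j\equiv\sum_{\mu'\in\mathcal M_N}R_{\mu'}\,\mu',\qquad R_{\mu'}=\sum_{j,\mu}p_{j\mu}G_{j\mu\mu'},
\end{equation}
modulo sums of products of forms of $\ga$ by monomials in $\FF$. The $G_{j\mu\mu'}$ are polynomials of degree $\le L$ in the components of $\FF$, with coefficients in $K[z,\nu]$. They do not depend on $T$.

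\stm{Lemma 5.2.1.} \emph{If $L$ is large enough, then for all large $T$ there are polynomials $p_{j\mu}$, not all zero and of size $O(T)$, such that every $R_{\mu'}$ lies in $z^T\kk[[z]]$.}

\begin{proof}
Take $c$ and $d_m$ in (F1) common to all the components of $\FF$, and put
$$d^*=\prod_{l=1}^Ld_{\lfloor T/l\rfloor}.$$
Consider a product of at most $L$ components. Its derivative of order $t<T$ at $z=0$ is a sum of multinomial coefficients times products of coefficients of indices $n_1\ge n_2\ge\cdots$, with $\sum n_l=t$. In particular $n_l\le T/l$.

It follows that the $d^*\,\partial_z^tG_{j\mu\mu'}(0,\nu)$, for $t<T$, are polynomials forming a set of size $O(T)$. Their degrees are at most $cT(1+\log L)+O(1)$. For $T$ large, the polynomial $d^*\,\partial_z^tR_{\mu'}(0,\nu)$ therefore has degree less than $c_1T\log L$, where $c_1$ does not depend on $L$ or $N$.

The vanishing of these polynomials for $t<T$ is a system of at most
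$$|\mathcal M_N|\,T\,(2c_1T\log L)^s$$
linear equations in the standard coordinates of the $p_{j\mu}$. The number of unknowns is at least $\frac12L|\mathcal M_N|(\delta T)^{s+1}$. Choose $L$ with $L\delta^{s+1}\ge4(2c_1\log L)^s$. There are then at least twice as many unknowns as equations. By Lemma 2.1.1, the equations can be written with integral coefficients of house $e^{O(T)}$. Siegel's lemma over $K$ gives a non-zero integral solution of house $e^{O(T)}$.
\end{proof}

\sub{5.3 Vanishing along the transported relation}

\stm{Proposition 5.3.1.} \emph{There is $\eta>0$ with the following property. For every large $T$ there is a form $P\in K[z,\nu][x]$, of degree at most $N$ and with coefficients of size $O(T)$, such that $P\notin\ga$ and}
$$\ord_{z=\xi}P^{(k)}(z,\lambda)>\eta T\qquad\text{\emph{for all} }k\in\bZ^s\cap[0,\eta T]^s .$$

\begin{proof}
Let $i$ be the least index with $P_i\ne0$, and put $P=P_i$. Then $P\notin\ga$, because $\mathcal M_{N-i}$ is a basis. Let $0<\eta<1$ and $k\in\bZ^s\cap[0,\eta T]^s$. Let $\beta\in K$ be a Taylor coefficient of order $\le\eta T$ of $P^{(k)}(z,\lambda)$ at $\xi$. Write
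$$\mathcal E=T+\eta T\log T .$$
The implied constants below do not depend on $\eta$, $k$ or $T$.

\emph{The matrices.} The matrix $B_k(z,\omega)^{\pm1}$ is a product of at most $s\eta T$ factors $B_{\mathbf 1_l}(z,\omega+k')^{\pm1}$ with $|k'|=O(T)$. The entries of each factor are Laurent polynomials of bounded degree. Their coefficients are values of fixed rational functions at $\omega+k'$, so they have a common denominator and house $T^{O(1)}$. Induction in the differential equation shows that the Taylor coefficients of $U_0$ at $\xi$, up to order $\eta T$, have a common denominator and house $e^{O(\mathcal E)}$. The same is then true for $U_k$. Also $\|U_k(z)\|\le e^{O(\mathcal E)}$ for $|z-\xi|\le|\xi|/2$.

\emph{Lower bound.} The Taylor coefficients at $\xi$ of the $p_{i\mu}(z,\omega+k)$ have house $e^{O(T)}$ and a common denominator at most $n!^{s+1}e^{O(T)}$. So $\beta$ has house $e^{O(\mathcal E)}$ and a denominator at most $n!^{s+1}e^{O(\mathcal E)}$. If $\beta\ne0$, taking the norm gives
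\begin{equation}\label{low}
\log|\beta|\ge-d(s+1)\,n\log T-O(\mathcal E)\ge-\frac{T\log T}{2\rho}-O(\mathcal E).
\end{equation}

\emph{Upper bound.} On the circle $|z|=T^{1/\rho}$ we have $|p_{j\mu}(z,\omega+k)|\le e^{O(T)}$. By \eqref{sys} and \eqref{growth}, we also have $\|\FF(z,\omega+k)\|\le e^{O(\mathcal E)}$ there. The entire function $R_{\mu'}(z,\omega+k)$ vanishes to order $T$ at $0$. By Schwarz's lemma,
$$|R_{\mu'}(z,\omega+k)|\le T^{-T/\rho}e^{O(\mathcal E)}\qquad\text{for }|z-\xi|\le|\xi|/2 .$$
Substitute $\nu=\omega+k$ and $x=w(\tau)U_k(z)$ in \eqref{cong}. By Lemma 5.1.1 and \eqref{U},
$$y(\tau)^i\sum_{j\ge i}P_j^{(k)}(z,w(\tau))\,y(\tau)^{j-i}=\sum_{\mu'}R_{\mu'}(z,\omega+k)\,\mu'\big(w(\tau)U_k(z)\big).$$
The sum on the left is entire in $\tau$. Since $y(0)=\lambda\varphi=0$, its value at $\tau=0$ is $P^{(k)}(z,\lambda)$. Apply the maximum principle on a fixed circle $|\tau|=\tau_0$ on which $y$ has no zero, and then Cauchy's inequality in $z$. This gives
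\begin{equation}\label{up}
\log|\beta|\le-\frac{T\log T}{\rho}+O(\mathcal E).
\end{equation}
For $\eta$ small and $T$ large, \eqref{low} and \eqref{up} are incompatible. Hence $\beta=0$.
\end{proof}

\section{Lifting of relations}

We first treat linear relations in a contiguous system.

\stm{Proposition 6.1.} \emph{Let $\FF$ be a contiguous system at $\omega$ and let $\xi\in K^\times$. Every row $\lambda\in K^v$ with $\lambda\FF(\xi,\omega)=0$ lifts.}

\medskip
Suppose that $\lambda$ does not lift, and keep the notation of Section 5. We eliminate the variables $x$ from the form $P$ of Proposition 5.3.1.

\stm{Lemma 6.2.} \emph{For every large $T$ there is a non-zero $\Delta\in K[z,\nu]$ of size $O(T)$ such that $\ord_{z=\xi}\Delta(z,\omega+k)\ge\eta T/2$ for all $k\in\bZ^s\cap[0,\eta T/2]^s$.}

\begin{proof}
Let $\mathcal N$ be the smallest $\kk(z)$-space of forms which contains $P$ and is stable under $\mathcal D$ and the $\mathcal S_i$. Its dimension $r$ is bounded independently of $T$. The span of the images of $P$ under words of length $\le l$ in these operators grows strictly with $l$ until it equals $\mathcal N$. So $\mathcal N$ has a basis of images of $P$ under words of length $<r$.

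After clearing a denominator independent of $T$, we obtain a basis $Q_1,\dots,Q_r\in K[z,\nu][x]$ whose coefficients have size $O(T)$. By \eqref{DS}, for $T$ large and $k$ as in the statement,
\begin{equation}\label{ordQ}
\ord_{z=\xi}Q_i^{(k)}(z,\lambda)\ge\eta T/2\qquad(1\le i\le r).
\end{equation}
Let $\Delta$ be a non-zero $r\times r$ minor of the matrix of coefficients of the $Q_i$. It has size $O(T)$.

Fix $k$. We may assume $\Delta(z,\omega+k)\not\equiv0$. The forms $Q_i(z,\omega+k,x)$ then span a $K(z)$-space $\mathcal N_k$ of dimension $r$. By Cramer's rule, $\mathcal N_k$ contains the specialization at $\nu=\omega+k$ of every element of $\mathcal N\cap\mathcal R[x]$. In particular, it is stable under the specialized operator $\mathcal D$.

Let $\mathcal O$ be the local ring of $K[z]$ at $\xi$. Choose an $\mathcal O$-basis $\widetilde Q_1,\dots,\widetilde Q_r$ of $\mathcal N_k\cap\mathcal O[x]$. This module is stable under $\mathcal D$. So the column $Y$ with entries $\widetilde Q_i(z,\lambda U_k(z))$ satisfies a linear differential system for which $\xi$ is an ordinary point.

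We claim that $Y(\xi)\neq0$. Otherwise $Y\equiv0$, and $Q^{(k)}(z,\lambda)\equiv0$ for every $Q\in\mathcal N\cap\mathcal R[x]$. Taking for $Q$ the images of $P$ under products of the $\mathcal S_i$ gives $P^{(k+l)}(z,\lambda)\equiv0$ for all $l\in\bN^s$. By \eqref{stab} this means $P\in\ga$, which is false.

Write $Q_i(z,\omega+k,x)=\sum_jC_{ij}\widetilde Q_j$ with $C\in\mathrm M_r(\mathcal O)$. By \eqref{ordQ}, the vector $CY$ vanishes to order at least $\eta T/2$ at $\xi$. So does $(\det C)Y$, and hence so does $\det C$. Finally, $\det C$ divides $\Delta(z,\omega+k)$ in $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Proposition 6.1]
If $\lambda$ did not lift, Lemma 6.2 would contradict Theorem 4.1.
\end{proof}

By Corollary 3.2.3, Theorem 1.1 is a special case of the next statement.

\stm{Theorem 6.3.} \emph{Let $F_1,\dots,F_m$ be $E$-families, let $\omega$ be non-resonant, and put $f_i=F_i(z,\omega)$. The $f_i$ are holonomic and meromorphic on $\bC$. If they satisfy a system $f'=Mf$ over $\Qb(z)$, then conclusions {\rm(1)} and {\rm(2)} of Theorem 1.1 hold at every $\xi\in\Qb^\times$ which is not a pole of $M$.}

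\begin{proof}
Enlarge $K$ so that it contains $\xi$ and the coefficients of $M$ and of the given relation $P$. Fix a degree $l$, and apply Lemma 3.3.1 to the monomials of degree $l$ in the $F_i$. We obtain a contiguous system $\FF'$ at a point $\omega'$. The case $l=1$ proves the first assertion.

Let $\mathcal O$ be as above, and let $\Lambda$ be the $\mathcal O$-module spanned by the components of $\FF'(z,\omega')$. By Proposition 6.1, an element of $\Lambda$ which vanishes at $\xi$ lies in $(z-\xi)\Lambda$. Consequently $\Lambda$ contains every element of $K(z)\Lambda$ that is holomorphic at $\xi$. In particular, it contains the $\mathcal O$-module $\Lambda_l$ spanned by the monomials of degree $l$ in the $f_i$.

Both modules are stable under $d/dz$, so $\Lambda/\Lambda_l$ has no torsion. An element of $\Lambda_l$ vanishing at $\xi$ therefore lies in $(z-\xi)\Lambda_l$. Applied to $P(f)$, this gives (1) after clearing a denominator equal to $1$ at $\xi$. It also shows that the values at $\xi$ of the monomials of degree $l$ span a $K$-space whose dimension is the rank of $\Lambda_l$. Adjoining the function $1$ and comparing the growth in $l$ of these two numbers gives (2).
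\end{proof}

\begin{proof}[Proof of Corollary 1.2]
Such an $f$ is entire and holonomic, and it is not rational. Let $m\ge1$ be maximal such that $1,f,\theta f,\dots,\theta^{m-1}f$ are linearly independent over $\Qb(z)$. These functions lie in $\mathbf E^*$, because $\theta=H_{2,1}-1$, and they satisfy a differential system. By Theorem 1.1, their values are linearly independent over $\Qb$ at every non-zero algebraic point which is not a pole of that system.
\end{proof}

\begin{proof}[Proof of Corollary 1.3]
Put $g_i=\alpha_i^{-1}H_{\alpha_i,\alpha_i+1}f_i\in\mathbf E^*$. Then $(\theta+\alpha_i)g_i=f_i$, and $g_i(1)$ is the $i$-th integral. Every value of an $E$-function at an algebraic point is the value at $1$ of an $E$-function.

Take finitely many $E$-functions, including the $f_i$, and the companion systems of $E$-operators annihilating them. This gives a vector $\mathbf e$ of $E$-functions satisfying a system whose only finite pole is $0$. By \cite[4.3]{A1} and \cite[4.5]{MR}, the entries of a fundamental matrix and of its inverse are linear combinations of products $z^a(\log z)^jE(z)$, with $a\in\bQ$ and $E$ an $E$-function. Apply Theorem 1.1(2) at $\xi=1$ to $\mathbf e$ and to $(\mathbf e,g_1,\dots,g_r)$. It then suffices to prove that the $g_i$ are algebraically independent over $\mathcal F=\bC(z,\mathbf e)$.

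Suppose they are not. The functions $z^{\alpha_i}g_i$ have derivatives in $\mathcal F'=\mathcal F(z^{\alpha_1},\dots,z^{\alpha_r})$. By the Kolchin--Ostrowski theorem \cite{Ko}, a non-trivial $\bC$-linear combination of them lies in $\mathcal F'$. The monodromy around $0$ preserves $\mathcal F'$ and multiplies these functions by distinct constants. So some $g_i$ lies in $\mathcal F'$. Being single-valued, it lies in $\mathcal F$.

A holonomic element of a Picard--Vessiot field belongs to the Picard--Vessiot ring \cite[1.38]{PS}. Hence the power series $g_i$ is a $\bC(z)$-combination of $E$-functions. Clear denominators with a monic polynomial and apply a $\Qb$-linear projection $\bC\to\Qb$ to the coefficients. We find that $pg_i$ is an $E$-function for some non-zero $p\in\Qb[z]$. An $E$-function vanishing at an algebraic point $\zeta$ remains an $E$-function after division by $z-\zeta$ (see \cite[4.1]{Be}; the case $\zeta=0$ is immediate). As $g_i$ is entire, it is an $E$-function, contrary to the assumption.

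It remains to prove the last assertion. Let $f=\sum a_nz^n/n!$ be an $E$-function which is not a polynomial, and put $R=\Qb[n][1/(n+c):c\in\bQ]$. Let $L_f$ be the $R$-module generated by all the shifts of the germ at infinity of the sequence $(a_n)$. The minimal operator of the $G$-function $\sum a_nz^n$ has rational exponents at $0$ and $\infty$. So the extreme coefficients of the corresponding recurrence are units of $R$, and $L_f$ is free of finite rank.

Suppose $f=(\theta+\alpha)g$, with $g$ an $E$-function and $\alpha$ irrational. Then $L_g/L_f$ is a torsion module of finite type. Its support is invariant under $n\mapsto n+1$, hence empty. So the non-zero element $(a_n)$ of $L_f$ is divisible in $L_f$ by the prime $n+\alpha$ of $R$. This happens for only finitely many $\alpha$.
\end{proof}

\end{document}
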